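\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\im}{\operatorname{im}}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title[Local systems and contractible closed geodesics]{Local systems on the free loop space and infinitely many contractible closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold with nonzero Euler characteristic such that $\pi_2(M)$ admits a nonzero $\pi_1(M)$-invariant homomorphism to $\Z/2$. We prove that every Riemannian metric on $M$ has infinitely many geometrically distinct contractible closed geodesics. The fundamental group is arbitrary and the metric may be degenerate. The proof combines the vanishing of free loop space homology with local coefficients, Smith theory, and time reversal.
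\end{abstract}

\maketitle

\section*{Introduction}

The closed geodesics problem asks whether every closed Riemannian manifold of dimension at least two has infinitely many geometrically distinct closed geodesics. Gromoll and Meyer~\cite{GM} proved that it does if the Betti numbers of the free loop space are unbounded. By Vigu\'e-Poirrier and Sullivan~\cite{VS}, this covers the simply connected manifolds whose rational cohomology needs two generators. The sphere $S^2$ was settled by Bangert~\cite{Bangert} and Franks~\cite{Franks}. Two recent preprints treat all spheres~\cite{OpenAI} and the simply connected compact rank one symmetric spaces~\cite{CDZ}.

When the fundamental group is infinite, one usually looks for geodesics in different free homotopy classes. This works for abelian and solvable groups~\cite{BH,Taimanov}, but no general result ensures that there are enough conjugacy classes, see~\cite{RT}. Other results require a generic metric. Contreras and Mazzucchelli~\cite{CM} treat generic metrics when $b_1(M)\neq0$. Shelukhin and Zhang~\cite{SZ} treat generic metrics when a higher homotopy group has nontrivial invariants or coinvariants under $\pi_1(M)$, and bumpy metrics when, in addition, there are infinitely many conjugacy classes.

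Our main result solves the problem for all metrics on a class of manifolds in which every finitely presented fundamental group occurs, and it does so with contractible geodesics alone. We say that a closed connected manifold $M$ satisfies \emph{condition~$(C_2)$} if there is a nonzero $\pi_1(M)$-invariant homomorphism
$$
\varphi:\pi_2(M)\to\Z/2 .
$$

\noindent{\bf Remark.} This is the case $\ell=2$ of condition~(C) of Albers, Frauenfelder and Oancea~\cite[\S1.2]{AFO}. It holds if the Hurewicz map $\pi_2(M)\to H_2(M;\Z/2)$ is nonzero, in particular if the universal cover is not spin. It also holds if the Hurewicz image in $H_2(M;\Z)$ is infinite, because that image is a finitely generated abelian group on which $\pi_1(M)$ acts trivially. This includes every closed symplectic manifold whose symplectic form does not vanish on $\pi_2$.

\medskip
\noindent{\bf Theorem.} {\it Let $M$ satisfy condition $(C_2)$ and $\chi(M)\neq0$. Then every Riemannian metric on $M$ has infinitely many geometrically distinct contractible closed geodesics.}
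\medskip

The theorem applies to $N\times\C P^k$, $k\ge1$, for every closed connected $N$ with $\chi(N)\ne0$, and to all $\C P^k$-bundles over closed aspherical manifolds with nonzero Euler characteristic. To our knowledge the conclusion is new already for $\Sigma_g\times S^2$, where $\Sigma_g$ is a surface of genus $g\geq2$. In this example the space of contractible loops is homotopy equivalent to $\Sigma_g\times LS^2$ and has bounded Betti numbers, so the criterion of Gromoll and Meyer does not apply to it. No finite cover is simply connected, so the results on spheres and projective spaces do not apply either.

Condition $(C_2)$ implies that $\pi_2(M)$ has nontrivial coinvariants. On the manifolds it covers, the theorem therefore removes the genericity assumption from~\cite{SZ}. For $S^2$ and $\C P^k$ it gives a short proof of known results. In dimension four the Euler characteristic can be dropped if all closed geodesics are counted.

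\medskip
\noindent{\bf Corollary.} {\it Let $M$ be a closed connected $4$-manifold whose Hurewicz map $\pi_2(M)\to H_2(M;\mathbb Q)$ is nonzero. Then every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics.}
\medskip

We do not solve the closed geodesics problem in general. In particular, the theorem says nothing in odd dimensions or when $\pi_2(M)=0$. Condition $(C_2)$ cannot simply be omitted, since a hyperbolic surface has no contractible closed geodesic. The proof must also use the symmetry of the metric under time reversal, since Katok's Finsler metrics on $S^2$ have only two closed geodesics~\cite{Ziller}.

The key ingredient comes from~\cite{AFO}, which builds on work of Ritter~\cite{Ritter} and on a remark of Seidel. A rank one local system $\cL$ on the free loop space which is nontrivial on based loops kills the unit of the Pontryagin ring, and with it the homology of the whole free loop space. In~\cite{AFO} this is used to bound a symplectic capacity. We use the following consequence: if there are only finitely many contractible closed geodesics, then the twisted homology of the sublevel sets of the energy has \emph{bounded total dimension}. This fails for constant coefficients.

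By Smith theory, this dimension cannot decrease when the level is multiplied by a prime $p$. It is therefore maximal on arbitrarily long intervals, where the Smith inequality becomes an equality. We show that equality forces time reversal to have Lefschetz number zero. Since $\cL$ has holonomy $\pm1$, time reversal does act on twisted homology, and its Lefschetz number is $\chi(M)$ at every regular level.

Localization at $\Z/p$ was applied to closed geodesics by Hingston~\cite{Hingston}. The idea of playing a Smith inequality against a uniform bound on the lifetime of homology classes is due to Shelukhin~\cite{Shelukhin}. \c{C}ineli, Ginzburg and G\"urel~\cite{CGG} applied it to dynamically convex Reeb flows on spheres. The uniform vanishing in Proposition~\ref{prop:vanishing} has a known counterpart in symplectic homology, see~\cite{GS}. We know the preprints~\cite{OpenAI,CDZ} only through their stated results, and claim no priority for anything that their methods may share with ours.

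\medskip
\noindent{\bf Convention.} Throughout, $p$ is an odd prime and (co)homology has coefficients in $\F_p$ or in a local system with fiber $\F_p$. The dimension of a graded vector space is its total dimension.

\section{Local systems on loop spaces and Smith theory}\label{sec:local}

In this section $M$ is a closed connected Riemannian manifold satisfying $(C_2)$, and $\varphi$ is fixed. Let $\Lambda$ be the space of contractible loops $S^1=\R/\Z\to M$ of class $H^1$. Put
$$
E(\gamma)=\int_0^1|\dot\gamma|^2\,dt,\qquad \Lambda^T=\{E\le T^2\},\qquad \Lambda^{<T}=\{E<T^2\}.
$$
Let $\Sigma$ be the set of lengths of nonconstant contractible closed geodesics. We call $T>0$ \emph{regular} if $T\notin\Sigma$. Then $T^2$ is a regular value of $E$.

The group $O(2)$ acts on $\Lambda$ and preserves $E$. It is generated by the rotations $\gamma\mapsto\gamma(\cdot+\theta)$ and by the time reversal $(\rho\gamma)(t)=\gamma(-t)$. The iterates of a loop are $\gamma^m(t)=\gamma(mt)$, and $E(\gamma^m)=m^2E(\gamma)$.

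\subsection{The local system}

A \emph{capping} of $\gamma\in\Lambda$ is a continuous map $w$ from the unit disk to $M$ with $w(e^{2\pi it})=\gamma(t)$. Two cappings of $\gamma$ glue to a sphere. Since $\varphi$ is invariant, it can be evaluated on this sphere, and we call the cappings equivalent if the value is zero. As $\varphi\neq0$, each loop has exactly two classes of cappings. We obtain a double cover
$$
\widehat\Lambda\to\Lambda
$$
with deck involution $\tau$. Let $\cL$ be the associated local system with fiber $\F_p$ and holonomy $\pm1$. For $X\subset\Lambda$ with preimage $\widehat X$, the group $H_\cdot(X;\cL)$ is the $(-1)$-eigenspace of $\tau_*$ on $H_\cdot(\widehat X)$, and likewise for pairs and for cohomology.

\begin{lemma}\label{lem:system}
\begin{enumerate}
\item The action of $O(2)$ lifts to an action on $\widehat\Lambda$ which commutes with $\tau$.
\item Over the constant loops $M\subset\Lambda$, the cover has a section which is fixed pointwise by $O(2)$.
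\item The pull-back of $\cL$ under $\gamma\mapsto\gamma^p$ is isomorphic to $\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O(2)$ act on cappings through its linear action on the disk. This changes the class of the sphere formed by two cappings at most by a sign, which does not affect the value of $\varphi$. This proves~(i). The constant cappings give~(ii).

For (iii), send $(\gamma,w)$ to $(\gamma^p,\,z\mapsto w(z^p))$. The sphere formed by two cappings is multiplied by $p$. Since $p$ is odd, we get a well-defined lift of the iteration map which commutes with $\tau$.
\end{proof}

We abbreviate
$$
V_T=H_\cdot(\Lambda^T;\cL),\qquad D(T)=\dim V_T,
$$
and write $V_{T,d}$ for the part of degree $d$. By Lemma~\ref{lem:system}(i), the twisted homology of any $O(2)$-invariant pair carries an involution $\rho$. It also carries the operator
$$
\Delta x=a_*([S^1]\times x)
$$
of degree one, where $a$ denotes the rotation action. We have $\rho\Delta=-\Delta\rho$. Maps induced by inclusions of invariant pairs, as well as connecting homomorphisms, commute with $\rho$, and commute with $\Delta$ up to sign.

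\subsection{Uniform vanishing}

The next statement is a quantitative form of the vanishing theorem~\cite[Theorem~1]{AFO}. We replace the Leray--Serre spectral sequence by a finite open cover in order to keep track of the energy.

\begin{proposition}\label{prop:vanishing}
There is a constant $\mu>0$, independent of $p$, such that the map $V_T\to V_{T+\mu}$ is zero for every $T>0$.
\end{proposition}

\begin{proof}
Cover $M$ by the interiors $U_1,\dots,U_N$ of closed embedded balls $B_1,\dots,B_N$. For each $i$ choose a continuous map $\sigma_i:B_i\times[0,1]\to\Lambda$ such that
\begin{itemize}
\item the loop $\sigma_i(x,s)$ is based at $x$, and is constant for $s=0,1$;
\item $\varphi$ takes the value $1$ on the sphere swept out by $s\mapsto\sigma_i(x,s)$.
\end{itemize}
To obtain it, choose such a smooth family at the center $x_i$ of $B_i$. Then transport it by diffeomorphisms $h_x$ of $M$ which depend smoothly on $x\in B_i$ and satisfy $h_{x_i}=\mathrm{id}$ and $h_x(x_i)=x$. Fix $C>0$ such that $E\le C^2$ on the images of all the $\sigma_i$.

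For loops $\gamma,\sigma$ with the same basepoint, let $\gamma*_\lambda\sigma$ be the loop which follows $\gamma$ on $[0,\lambda]$ and $\sigma$ on $[\lambda,1]$. If $E(\gamma)\le T^2$, $E(\sigma)\le C^2$ and $\lambda=T/(T+C)$, then
$$
E(\gamma*_\lambda\sigma)=\frac{E(\gamma)}{\lambda}+\frac{E(\sigma)}{1-\lambda}\le(T+C)^2 .
$$
For $U\subset M$ write $\Lambda^T(U)=\{\gamma\in\Lambda^T:\gamma(0)\in U\}$, and consider
$$
f_s:\Lambda^T(U_i)\to\Lambda^{T+C}(U_i),\qquad f_s(\gamma)=\gamma*_\lambda\sigma_i(\gamma(0),s).
$$
The map $f_0=f_1$ appends a constant loop. Letting $\lambda$ increase to $1$ gives a homotopy from $f_0$ to the inclusion $\iota$ inside $\Lambda^{T+C}(U_i)$. All these homotopies preserve $\gamma(0)$.

We lift the homotopies to $\widehat\Lambda$, starting from the inclusion $\hat\iota$. Along the closed path $s\mapsto f_s(\gamma)$ a capping changes by a sphere on which $\varphi=1$. Hence $\hat f_1=\tau\hat f_0$, and $\hat\iota$ is homotopic to $\tau\hat\iota$. On twisted homology this reads $\iota_*=-\iota_*$, so that $\iota_*=0$. Since basepoints are preserved, the same holds for the pairs $(\Lambda^T(U_i),\Lambda^T(U))$ with $U\subset U_i$.

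Put $W_0=\emptyset$ and $W_i=U_1\cup\dots\cup U_i$. Taking $U=U_i\cap W_{i-1}$ and using excision, we see that
$$
H_\cdot(\Lambda^T(W_i),\Lambda^T(W_{i-1});\cL)\to H_\cdot(\Lambda^{T+C}(W_i),\Lambda^{T+C}(W_{i-1});\cL)
$$
is zero for all $T>0$. Thus a class in $H_\cdot(\Lambda^T(W_i);\cL)$ comes from $W_{i-1}$ once the level has been raised by $C$. Applying this for $i=N,\dots,1$ proves the claim with $\mu=NC$.
\end{proof}

\subsection{The Smith inequality and its equality case}

\begin{proposition}\label{prop:smith}
Let $T$ be regular. Then $T/p$ is regular, and
$$
D(T/p)\le D(T)<\infty .
$$
If $D(T/p)=D(T)$, then $\Delta=0$ on $V_T$.
\end{proposition}

\begin{proof}
The first assertion follows from $p\Sigma\subset\Sigma$.

Let $G=\Z/p\subset S^1$ and let $X$ be the preimage of $\Lambda^T$ in $\widehat\Lambda$. Consider broken geodesics with equally spaced break points whose number is a large multiple of $p$. The standard deformation retraction of $\Lambda^T$ onto these~\cite[\S16]{Milnor} is $G$-equivariant. Since $T$ is regular, $X$ is therefore equivariantly homotopy equivalent to a compact manifold with boundary on which $G$ acts smoothly. In particular $D(T)<\infty$.

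The localization theorem~\cite[Chapter~VII, \S1]{Bredon} states that, for such a space, restriction to the fixed set is an isomorphism on Borel cohomology in all large degrees $k$:
$$
H^k_G(X)\cong H^k_G(X^G)=\bigoplus_j H^{k-j}(BG)\otimes H^j(X^G).
$$
This is natural with respect to $\tau$. We indicate $(-1)$-eigenspaces of $\tau$ by a superscript~$-$.

As $p$ is odd, $G$ acts trivially on the two-point fiber over any $G$-fixed loop. Hence $X^G$ is the full preimage of $(\Lambda^T)^G$. The latter consists of the $p$-fold iterates which lie in $\Lambda^T$. The iterates of \emph{contractible} loops form an open and closed subset of it, homeomorphic to $\Lambda^{T/p}$. Each $H^i(BG)$, $i\ge0$, is one-dimensional, so Lemma~\ref{lem:system}(iii) gives
\begin{equation}\label{eq:lower}
\dim H^k_G(X)^-\ge D(T/p)\qquad\text{for all large }k.
\end{equation}

The group $G$ acts trivially on $H^\cdot(X)$, because it lies in the connected group $S^1$. The spectral sequence of the Borel fibration therefore has a summand
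$$
E_2^{i,j}=H^i(BG)\otimes H^j(X)^-\ \Longrightarrow\ H^{i+j}_G(X)^- .
$$
In each large total degree this page has dimension $D(T)$. Together with~\eqref{eq:lower}, this proves the inequality.

If equality holds, then $d_2$ vanishes in all large total degrees. In the spectral sequence of the Borel fibration for $S^1$ we have $d_2(1\otimes x)=\pm u\otimes\Delta^*x$, where $u$ generates $H^2(BS^1)$ and $\Delta^*$ is dual to $\Delta$. The powers of $u$ restrict to nonzero classes on $BG$. By naturality,
$$
d_2(u^i\otimes x)=\pm u^{i+1}\otimes\Delta^*x
$$
in the spectral sequence for $G$. Taking $i$ large, we get $\Delta^*x=0$ for all $x\in H^\cdot(X)^-$.
\end{proof}

\section{Bounded twisted homology and closed geodesics}\label{sec:geodesics}

We keep the notation of \S\ref{sec:local} and make the following assumption.

\medskip
\noindent(F) {\it There are prime closed geodesics $c_1,\dots,c_r$ such that every nonconstant contractible closed geodesic lies on the $O(2)$-orbit of some iterate $c_j^m$.}
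\medskip

Our goal is to show that $\chi(M)=0$. We may assume $r\ge1$. Let $\ell_j$ be the length of $c_j$ and $\ell=\min_j\ell_j$. Then $\Sigma\subset\bigcup_j\ell_j\N$ is discrete, and the nonconstant critical points of $E$ in $\Lambda$ form isolated circles.

\subsection{Local homology}

For $S\in\Sigma$ let $K_S$ be the set of critical points with $E=S^2$, and put
$$
C_S=H_\cdot(\Lambda^{<S}\cup K_S,\Lambda^{<S};\cL).
$$
Choose regular values $S^-<S<S^+$ such that $[S^-,S^+]\cap\Sigma=\{S\}$. By Morse theory for isolated critical orbits~\cite{GM,Chang}, the inclusions $\Lambda^{S^-}\subset\Lambda^{<S}$ and $\Lambda^{<S}\cup K_S\subset\Lambda^{S^+}$ are homotopy equivalences. All four spaces are $O(2)$-invariant. We obtain an exact sequence
\begin{equation}\label{eq:les}
\cdots\to C_{S,d+1}\stackrel{\delta}{\longrightarrow}V_{S^-,d}\to V_{S^+,d}\to C_{S,d}\stackrel{\delta}{\longrightarrow}\cdots
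\end{equation}
whose maps commute with $\rho$, and with $\Delta$ up to sign. The maps $V_T\to V_{T'}$ are isomorphisms if $[T,T']$ consists of regular values. For $0<T<\ell$, the inclusion $M\subset\Lambda^T$ is a homotopy equivalence.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item There is a constant $b$, independent of $S$ and $p$, such that $\dim C_S\le b$.
\item We have $C_S=A\oplus\rho A$ for a graded subspace $A$ with $\Delta A\subset A$.
\item If $S\notin\bigcup_jp\ell_j\N$, then $\ker\Delta=\im\Delta$ on $C_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $K_S$ consists of at most $2r$ circles $S^1\cdot c$, where $c$ is an iterate $c_j^m$ or its reverse, and $m=S/\ell_j$. Such a circle has an invariant tubular neighborhood $S^1\times_{\Z/m}\cD$, where the slice $\cD$ is a ball in a Hilbert space. Put $\cD^-=\cD\cap\Lambda^{<S}$. By excision, $C_S$ is the direct sum over these circles of the $\Delta$-invariant subspaces
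$$
C(c)=H_\cdot\big(S^1\times_{\Z/m}(\cD^-\cup\{c\},\cD^-);\cL\big).
$$

(i) The local system is trivial on $\cD$. The Wang sequence of the bundle over $S^1/(\Z/m)$ gives
$$
\dim C(c)\le2\dim H_\cdot(\cD^-\cup\{c\},\cD^-).
$$
We use the following results of Gromoll and Meyer~\cite{GM0,GM}. Up to a shift of degree, the group on the right is the local homology of an isolated critical point of a smooth function on a finite-dimensional manifold, namely the energy on a characteristic submanifold. As $c$ runs through the isolated iterates of a closed geodesic, only finitely many such functions are needed, up to rescaling. Each of them has finitely generated local homology over $\Z$. This gives a bound which is independent of $m$ and of the coefficient field.

(ii) Time reversal preserves none of the circles. Indeed, $c(-t)=c(t+\theta)$ for all $t$ would imply $\dot c(\theta/2)=0$. Choose one circle from each pair exchanged by $\rho$, and let $A$ be the sum of the corresponding spaces $C(c)$.

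(iii) Here $p\nmid m$. By the transfer, $C(c)$ is the space of $\Z/m$-invariants in the twisted homology of $S^1\times(\cD^-\cup\{c\},\cD^-)$. The pull-back of $\cL$ to $S^1\times\cD$ is $S^1$-equivariantly trivial, so this homology is
$$
H_\cdot(S^1)\otimes H_\cdot(\cD^-\cup\{c\},\cD^-).
$$
On it, $\Delta$ sends $[\mathrm{pt}]\otimes x$ to $[S^1]\otimes x$ and sends $[S^1]\otimes x$ to zero. Thus $\ker\Delta=\im\Delta$. The action of $\Z/m$ commutes with $\Delta$, and taking invariants is exact because $p\nmid m$.
\end{proof}

For a finite-dimensional $\F_p$-vector space $W$ with an involution $\rho$, define the \emph{integer}
$$
s(W)=\dim\ker(\rho-1)-\dim\ker(\rho+1).
$$
As $p$ is odd, $s$ is additive in equivariant short exact sequences. It vanishes on spaces of the form $A\oplus\rho A$.

\begin{lemma}\label{lem:lefschetz}
For every regular $T$ we have $\sum_d(-1)^ds(V_{T,d})=\chi(M)$.
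\end{lemma}

\begin{proof}
For small $T$, Lemma~\ref{lem:system}(ii) identifies $V_T$ with $H_\cdot(M)$, on which $\rho$ acts as the identity. By Lemma~\ref{lem:local}(ii) we have $s(C_{S,d})=0$ for all $S$ and $d$. The exact sequence~\eqref{eq:les} then shows that the sum does not change when $T$ crosses a point of $\Sigma$.
\end{proof}

\subsection{Intervals of maximal dimension}

\begin{lemma}\label{lem:bounded}
There is a positive integer $B$, independent of $p$, such that $D(T)\le B$ for all regular $T$.
\end{lemma}

\begin{proof}
Choose a regular value $T'\in[T+\mu,T+\mu+1]$. By Proposition~\ref{prop:vanishing}, the connecting map $H_{\cdot+1}(\Lambda^{T'},\Lambda^T;\cL)\to V_T$ is onto. Hence
$$
D(T)\le\sum_{S\in\Sigma\cap(T,T')}\dim C_S\le b\,r\Big(1+\frac{\mu+1}{\ell}\Big).\qedhere
$$
\end{proof}

Since $\mu$ and $B$ do not depend on $p$, we can now fix an odd prime $p$ such that
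\begin{equation}\label{eq:p}
\frac{p\ell}{r+1}>(B+1)\mu .
\end{equation}

\begin{proposition}\label{prop:interval}
There is an open interval $J\subset(0,\infty)$ of length greater than $(B+1)\mu$ such that
\begin{enumerate}
\item $D$ takes the same value at all regular $T\in J$;
\item $\Delta=0$ on $V_T$ for all regular $T\in J$;
\item $J$ is disjoint from $\bigcup_jp\ell_j\N$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bounded}, the function $D$ attains a maximum $D_0$ on the set of regular values. It is locally constant there, so it equals $D_0$ on some open interval $I$ of regular values. Let $k\ge1$ and let $T\in p^kI$ be regular. By Proposition~\ref{prop:smith}, all the $T/p^i$ are regular and
$$
D_0\ge D(T)\ge D(T/p)\ge\dots\ge D(T/p^k)=D_0 .
$$
Thus $D(T)=D(T/p)=D_0$, and the same proposition gives $\Delta=0$ on $V_T$.

For large $k$, the interval $p^kI$ contains an open interval of length $p\ell$. This contains at most one point of each of the $r$ sets $p\ell_j\N$. Removing these points leaves a component $J$ of length at least $p\ell/(r+1)$, and we conclude by~\eqref{eq:p}.
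\end{proof}

\begin{proposition}\label{prop:balanced}
For every regular $T\in J$ and every degree $d$ we have $s(V_{T,d})=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: crossing one critical level.} Let $S\in\Sigma\cap J$ and choose $S^\pm\in J$. Put $Z=\ker\delta\subset C_S$. By~\eqref{eq:les},
$$
D(S^+)-D(S^-)=\dim Z-(\dim C_S-\dim Z).
$$
The left side is zero by Proposition~\ref{prop:interval}(i), so $\dim Z=\frac12\dim C_S$. By Proposition~\ref{prop:interval}(ii) we have $\delta\Delta=\pm\Delta\delta=0$, so $\im\Delta\subset Z$. By Proposition~\ref{prop:interval}(iii) and Lemma~\ref{lem:local}(iii), the space $\im\Delta=\ker\Delta$ also has dimension $\frac12\dim C_S$. Therefore
$$
Z=\im\Delta=\ker\Delta .
$$
In particular $\Delta$ induces isomorphisms $C_{S,d+1}/Z_{d+1}\cong Z_{d+2}$. Moreover $Z=\Delta A\oplus\rho(\Delta A)$ by Lemma~\ref{lem:local}(ii), so $s(Z_d)=0$ for all $d$.

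The sequence~\eqref{eq:les} breaks into $\rho$-equivariant exact sequences
$$
0\to C_{S,d+1}/Z_{d+1}\to V_{S^-,d}\to V_{S^+,d}\to Z_d\to0 .
$$
We read off that, for all $d\in\Z$,
\begin{align}
s(V_{S^+,d})&=s(V_{S^-,d}),\label{eq:s}\\
\dim V_{S^+,d}&=\dim V_{S^-,d}-\dim Z_{d+2}+\dim Z_d,\label{eq:dim}\\
\dim\ker(V_{S^-,d}\to V_{S^+,d})&=\dim Z_{d+2}.\label{eq:ker}
\end{align}
By~\eqref{eq:s}, the integer $s(V_{T,d})$ is the same for all regular $T\in J$. It remains to show that, for each $d$, the space $V_{T,d}$ is zero for some regular $T\in J$.

\smallskip
\emph{Step 2: each degree is vacated.} Fix $d$ and put
$$
N(T)=\sum_{i\ge0}\dim V_{T,d-2i},\qquad\text{so that}\qquad 0\le N(T)\le B.
$$
We sum~\eqref{eq:dim} over the degrees $d,d-2,\dots$. The sum telescopes, since $Z$ vanishes in negative degrees. Using~\eqref{eq:ker} we obtain
$$
N(S^-)-N(S^+)=\dim\ker(V_{S^-,d}\to V_{S^+,d}).
$$
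Thus $N$ is nonincreasing on the regular values in $J$. If $T<T'$ are two such values and $N(T)=N(T')$, then $V_{T,d}\to V_{T',d}$ is a composition of injective maps. If in addition $T'\ge T+\mu$, this map is zero by Proposition~\ref{prop:vanishing}, and hence $V_{T,d}=0$.

Since $J$ is longer than $(B+1)\mu$, it contains regular values $T_0<\dots<T_{B+1}$ with $T_{i+1}\ge T_i+\mu$. The integer $N$ cannot drop $B+1$ times. So $N(T_i)=N(T_{i+1})$ for some $i$, and $V_{T_i,d}=0$.
\end{proof}

\subsection{Proofs of the results in the Introduction}

\begin{proof}[Proof of the Theorem]
Suppose that some metric has only finitely many geometrically distinct contractible closed geodesics. Then (F) holds. For a regular $T\in J$, Lemma~\ref{lem:lefschetz} and Proposition~\ref{prop:balanced} give
$$
\chi(M)=\sum_d(-1)^ds(V_{T,d})=0,
$$
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of the Corollary]
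The hypothesis passes to the orientation cover, and the conclusion descends from it. We may thus assume that $M$ is oriented. Condition $(C_2)$ holds by the Remark in the Introduction, so the Theorem applies if $\chi(M)\ne0$.

If $\chi(M)=0$, then $2b_1(M)=2+b_2(M)\ge3$, and so $b_1(M)\ge2$. Choose infinitely many pairwise nonproportional classes in $H_1(M;\Z)/\mathrm{torsion}$. Shortest loops in these classes are geometrically distinct closed geodesics.
\end{proof}

\section{Further directions}

We close with three questions which the argument leaves open.

\begin{enumerate}
\item Is condition $(C_2)$ alone sufficient? Propositions~\ref{prop:interval} and~\ref{prop:balanced} do not use $\chi(M)\neq0$. What is missing is an invariant of the involution $\rho$ which is finer than the Lefschetz number and survives all critical levels.
\item Can $\pi_2$ be replaced by a higher homotopy group? Our proof would need a coefficient system of finite rank which kills the homology of $\Lambda$ and is compatible with both iteration and time reversal.
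\item Does the theorem extend to Reeb flows on fiberwise starshaped hypersurfaces in $T^*M$ which are invariant under fiberwise multiplication by $-1$? No estimate on Morse indices enters \S\ref{sec:geodesics}, so the main task is to establish Proposition~\ref{prop:smith}, including its equality case, for symplectic homology with local coefficients.
\end{enumerate}

\end{document}
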